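\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\halt}{\mathrm{halt}}
\newcommand{\start}{\mathrm{start}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\wK}{\widetilde K}
\newcommand{\wZ}{\widetilde Z}

\begin{document}

\title{$\B$-bounded cohomology of groups with quadratic Dehn function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ji, Ogle and Ramsey showed that a group with quadratic Dehn function can have an exponential second Dehn function, and that the comparison map from $\B$-bounded to ordinary cohomology need be neither injective nor surjective when $\B$ is subexponential. We show that the true boundary for these phenomena is computability. For every recursive function $f$ we construct a group with a finite $3$-dimensional classifying space, quadratic Dehn function, and second Dehn function at least $f$. Its comparison map with trivial coefficients is neither injective nor surjective for any bounding class which bounds the polynomials but not $f$. Neither the quadratic bound, nor the dimension, nor the range of $f$ can be improved. We give analogues in every dimension and for closed aspherical manifolds. The same construction yields finitely presented subgroups of right-angled Artin groups with arbitrarily large recursive Dehn functions.
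\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a finitely generated group and $\B$ a bounding class of functions. The cochains on $G$ whose growth in the word metric is controlled by $\B$ form a subcomplex of the bar complex, and the inclusion induces the \underline{comparison map}
\[
\Phi^*_{\B}:\B H^*(G)\to H^*(G)=H^*(G;\C).
\]
The behavior of this map is closely tied to the Dehn functions of $G$. Write $\cP$ and $\mathcal E$ for the polynomial and the simple exponential bounding classes. Theorem A of Ji, Ogle and Ramsey \cite{JOR} consists of three examples: for $\cP\preceq\B\prec\mathcal E$, a group for which $\Phi^*_\B$ is not surjective; a group for which it is not injective; and a $5$-dimensional solvmanifold group, due to Arzhantseva and Osin, whose first Dehn function is quadratic and whose second is at least exponential. All three come from exponentially distorted subgroups, and they leave the following questions.

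\begin{itemize}
\item[Q1.] How large can the second Dehn function be when the first is quadratic?
\item[Q2.] For which $\B$ does a quadratic Dehn function, together with a finite classifying space, force $\Phi_\B^*$ to be surjective, or injective?
\end{itemize}

Several results bear on Q1. Non-uniform lattices of higher rank have polynomial filling functions up to a critical dimension, and an exponential one there \cite{LY}. Barnard, Brady and Dani \cite{BBD} realized every finite tower of exponentials as a second Dehn function. They also explain \cite[Remark 1.2]{BBD} why the standard simulations of Turing machines in groups with polynomial Dehn function are unlikely to give groups of type $F_3$. Young \cite{Y1} obtained non-recursive higher filling functions, but from groups with unsolvable word problem. In the other direction, Papasoglu \cite{Pa} proved that the second geometric Dehn function always has a recursive upper bound. We know of no earlier group with polynomial first and super-exponential second Dehn function.

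We answer both questions. Below, $\delta^j_G$ and $d^j_G$ are the geometric and homological Dehn functions, which measure fillings of $j$-spheres and of $j$-cycles.

\medskip
{\bf\underline{Theorem A}}
Let $f:\N\to\N$ be recursive and let $k\ge1$. There is a subgroup $G$ of a right-angled Artin group, with a finite $(k+1)$-dimensional classifying space, such that:
\begin{itemize}
\item[A1.] If $k\geq 2$, then $\delta^1_G$ is quadratic, and $\delta^j_G$ and $d^j_G$ are polynomially bounded for all $j<k$.
\item[A2.] $\delta^k_G(n)\ge f(n)$ and $d^k_G(n)\ge f(n)$ for all large $n$.
\item[A3.] If $f$ is not $\B$-bounded, then $\Phi^{k+1}_\B$ is not surjective.
\item[A4.] If $f$ is not $\B$-bounded and $\B\succeq\cP$, then the kernel of $\Phi^{k+2}_\B$ has uncountable dimension.
\end{itemize}
\medskip

The case $k=2$ is sharp in four respects. A subquadratic Dehn function implies hyperbolicity \cite{Ol}, and then all the Dehn functions are linear. By Papasoglu's theorem, $f$ cannot be taken beyond the recursive functions. A contractible $2$-complex has no non-zero $2$-cycles, so the dimension cannot be lowered. Finally, a quadratic Dehn function makes every class of degree at most $2$ polynomially bounded (Lemma \ref{lem:rep}), so the degree in A3 is the least possible.

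The case $k=1$ is of separate interest. It gives finitely presented subgroups of right-angled Artin groups, and hence of $SL_n(\Z)$, with arbitrarily large recursive Dehn functions. The largest examples known to us were exponential inside right-angled Artin groups \cite{Br2}, and towers of exponentials inside CAT(0) groups \cite{BT}. Brady and Tran \cite{BT} ask for super-exponential examples in the first setting and Ackermannian ones in the second, and Theorem A supplies both. Among residually finite groups, such Dehn functions were first obtained in \cite{KMS}.

The answer to Q2 is as follows.

\medskip
{\bf\underline{Theorem B}}
For a composable bounding class $\B\succeq\cP$, the following are equivalent.
\begin{enumerate}
\item[(1)] Every recursive function is $\B$-bounded.
\item[(2)] Every group of type $F_\infty$ with solvable word problem is strongly $\B$-isocohomological.
\item[(3)] $\Phi^3_\B$ is surjective for every group with quadratic Dehn function and a finite $3$-dimensional classifying space.
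\item[(4)] $\Phi^4_\B$ is injective for every such group.
\end{enumerate}
\medskip

The examples can also be turned into manifolds.

\medskip
{\bf\underline{Theorem C}}
For every recursive $f$ and every $d\ge6$ there is a closed orientable aspherical $d$-manifold whose fundamental group satisfies A1--A4 with $k=2$.
\medskip

We do not know whether Theorem C holds in dimensions $4$ and $5$. Nor do we claim that the polynomial bounds in A1 are optimal for $1<j<k$.

The construction starts from the groups of Bestvina and Brady \cite{BB}. When the defining complex is a $k$-sphere, such a group fails to be of type $F_{k+1}$ because it carries one essential $k$-sphere for each integer height; see also \cite{DL,L}. We use this integer as the register of a machine. In a suitable graph of such groups, crossing an edge changes the height by an affine map, and by Conway's encoding \cite{Co} such maps can perform any computation. The spheres are filled only at the halting vertex. If the machine halts from every configuration, the infinitely many cells cancel and the group has a finite classifying space, but the filling of a sphere has to follow the computation. The vertex groups lack the finiteness properties required by the combination theorems of \cite{SW,LW}, which is why those theorems do not apply. Machines halting from every configuration were used, in a different way, in \cite{KMS}.

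For the upper bounds we push fillings from a CAT(0) cube complex to a level set, as in \cite{ABDDY}. Chang, Garc\'ia-Mej\'ia and Migliorini \cite{CGM} showed that the Dehn function of a Bestvina--Brady group is governed by the joins in its defining graph, and joins play the same role here. Their theorem does not cover our groups. We give a direct argument, which combines medians with an adaptive dyadic subdivision of the kind used in \cite{Y2}.

The paper is arranged as follows. Section 2 fixes terminology and constructs the machines. In section 3 we define the groups and prove that they have finite classifying spaces. Section 4 contains the proof of A1. In section 5 we turn the output of the machine into cocycles, and deduce A2--A4 and Theorems B and C.

\section{Preliminaries}

We write $a\lesssim b$ if $a\le cb$ for a constant $c$ which depends only on the group under discussion and on auxiliary choices fixed in advance.

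\subsection{Bounding classes}

We use the terminology of \cite[\S2]{JOR}. A \underline{bounding class} $\B$ is a countable set of positive non-decreasing functions on $\R_+$ which contains $1$, and which contains an upper bound for each positive rational combination of its members and for each function $b(cx+c)$ with $b\in\B$, $c\in\N$. It is \underline{composable} if it also contains an upper bound for each composite of its members. A function is \underline{$\B$-bounded} if it lies below a member of $\B$, and $\B\succeq\B'$ means that all members of $\B'$ are $\B$-bounded.

Let $C_*(EG)$ be the homogeneous bar resolution of $G$. An invariant cochain $w:G^{j+1}\to\C$ is \underline{bounded by $b$} if
\[
|w(g_0,\dots,g_j)|\le b(\operatorname{diam}\{g_0,\dots,g_j\}),
\]
the diameter being taken in a word metric. The cochains bounded by members of $\B$ compute $\B H^*(G)$. The group is \underline{strongly $\B$-isocohomological} if the comparison map is bijective for all the bornological coefficient modules of \cite{JOR}. Non-trivial coefficients occur in this paper only in Theorem B(2).

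\subsection{Dehn functions}

Let $Z$ be a finite simplicial $K(G,1)$ with universal cover $\wZ$, and let $\|\cdot\|$ be the $\ell^1$-norm on integral cellular chains. Then $d^j_G(n)$ is the least number such that every $j$-cycle in $\wZ$ of norm at most $n$ bounds a chain of at most that norm. The function $\delta^j_G$ is defined in the same way from admissible maps of spheres and balls \cite{BBFS}, and $\delta_G^1$ is the usual Dehn function. Up to the usual equivalence, $\delta^j_G$ is bounded by $d^j_G$ for $j\ge2$; see \cite{ABDY,Y1}. By the deformation theorem, upper bounds may be proved with Lipschitz discs and Lipschitz chains \cite[Ch.~10]{E}, \cite{Br1}. The following lemma is standard.

\begin{lemma}\label{lem:rep}
Let $(D^j)$ be either of the sequences $(d^j_G)$, $(\delta^j_G)$, and suppose $D^j$ is polynomially bounded for $j<k$. Then every class in $H^j(G)$, $j\le k$, has a polynomially bounded representative. Every class in $H^{k+1}(G)$ has a representative bounded by $c\max\{1,D^k((x+2)^c)\}$ for some $c$.
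\end{lemma}

\begin{proof}
Define an equivariant map $EG\to\wZ$ one skeleton at a time, sending edges to geodesic edge paths and each higher simplex to a least filling of the image of its boundary. In the homological case do the same with chains. If $v_j(x)$ is the largest volume assigned to a $j$-simplex of diameter at most $x$, then $v_1(x)\lesssim x$ and $v_{j+1}(x)\le D^j((j+2)v_j(x))$. Now pull back a cocycle from the finite complex $Z$.
\end{proof}

\subsection{Cube complexes}

For the facts in this paragraph see \cite{BH,Ch}. Let $X$ be a CAT(0) cube complex. After choosing a base vertex, we may identify each vertex with the finite set of hyperplanes separating it from the base vertex. The combinatorial distance between two vertices is then the size of their symmetric difference. The \underline{median} of three vertices, which consists of the hyperplanes belonging to at least two of them, is a vertex. In particular, an intersection of two vertices is a vertex. Two hyperplanes cross if and only if all four intersections of their half-spaces contain vertices. The \underline{hull} of a set of vertices is the least convex subcomplex containing it, and its hyperplanes are those which separate two vertices of the set.

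\begin{lemma}\label{lem:fill}
In a finite CAT(0) cube complex with $N$ hyperplanes, every reduced cycle $z$ bounds a chain of norm at most $N\|z\|$.
\end{lemma}

\begin{proof}
A half-space with the fewest vertices is one side $J\times\{1\}$ of the carrier $J\times[0,1]$ of its hyperplane. Pushing this side to $J\times\{0\}$ changes $z$ by the boundary of a chain of norm at most $\|z\|$. It does not increase the norm of $z$, and it moves $z$ into a convex subcomplex with fewer hyperplanes. Use induction.
\end{proof}

We also need Smale's theorem \cite{Sm} in the following form. A proper surjection of locally finite complexes, all of whose point preimages are $(m-1)$-connected polyhedra, induces isomorphisms on $\pi_j$ for $j<m$. In particular it is a homotopy equivalence if the preimages are contractible.

\subsection{Arithmetic machines}

\begin{definition}
An \underline{arithmetic machine} is a finite directed graph $M$ without loops, whose vertices are called states, together with the following data. There is a state $\halt$ with no outgoing edges. Each edge $e$, from $e_0$ to $e_1$, carries two maps
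\[
\iota_{e,i}(n)=\alpha_{e,i}n+\beta_{e,i},\qquad \alpha_{e,i},\beta_{e,i}\in\Z,\quad\alpha_{e,i}\ge1,\quad i=0,1.
\]
For each state $v\ne\halt$, the sets $\iota_{e,0}(\Z)$ with $e_0=v$ are required to partition $\Z$.
\end{definition}

A \underline{configuration} is a pair $(v,n)$ consisting of a state and an integer. The successor of $(e_0,\iota_{e,0}(n))$ is $(e_1,\iota_{e,1}(n))$, so each non-halting configuration has exactly one successor. The machine is \underline{total} if every configuration $y$ leads to a halting one, which we then denote by $(\halt,P(y))$.

\begin{lemma}\label{lem:machine}
For each recursive $g:\N\to\N$ there is a total arithmetic machine with a state $\start$ and an edge $e^*$ leaving it, such that $\iota_{e^*,0}$ is the identity and
\[
P\bigl(\start,(3^m-1)/2\bigr)\ge g(m)\qquad\text{for all } m.
\]
\end{lemma}

\begin{proof}
A counter machine has finitely many counters with values in $\N$. Each instruction either adds $1$ to a counter, or branches on whether a counter is zero and subtracts $1$ if it is not. Some counter machine $M_0$ computes $g$ when started with all counters but the input empty \cite{Mi}. Add four counters $I,B,C,A$ and run this program.
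\begin{enumerate}
\item Empty $C$, $A$ and the counters of $M_0$.
\item Add $1$ to $B$. Copy $I$ to the input of $M_0$ and $B$ to $C$, using $A$ to restore $I$ and $B$.
\item Run $M_0$, subtracting $1$ from $C$ before each step. If $C$ is found empty, return to (1). If $M_0$ halts, halt.
\end{enumerate}
Each loop within a stage decreases a counter which that loop never increases. So from any instruction and any counter values, the program either halts or reaches the beginning of (1). From there, successive rounds preserve $I$ and increase $B$, so the program halts with output $g(I)$.

Assign distinct odd primes to the counters, with $3$ assigned to $I$. Let $n\in\Z$ encode the counter values given by the exponents of these primes in the non-zero integer $2n+1$. For one of the primes $p$, put $\mu(n)=pn+(p-1)/2$, so that $2\mu(n)+1=p(2n+1)$. An addition becomes an edge with maps $(\mathrm{id},\mu)$. A branch becomes an edge with maps $(\mu,\mathrm{id})$, together with an edge having both maps $n\mapsto pn+r$ for each residue $r\ne(p-1)/2$ modulo $p$. Remove loops by inserting states with a single outgoing identity edge, and join a new state $\start$ to the beginning of (1) by an identity edge. The result is total. When $2n+1=3^m$, the final value satisfies $2P+1\ge3^{g(m)}\ge 2g(m)+1$.
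\end{proof}

\section{The group associated to a machine}

Fix $k\ge1$ and a total arithmetic machine $M$ with at least one edge.

\subsection{The complex of labels}

Let $\Delta$ be a $(k+1)$-simplex. Let $M'$ be the barycentric subdivision of $M$, and denote the midpoint of an edge $e$ again by $e$. A \underline{label} is a cell of the polyhedral complex
\[
(\partial\Delta\times M')\ \cup\ (\Delta\times\halt)\ \cup\ \bigcup_e(\Delta\times e).
\]
The labels $\theta_e=\Delta\times e$ are \underline{stable}, and all others are \underline{live}. Labels are ordered by inclusion. A non-empty intersection of labels is a label, so a non-empty set of labels with an upper bound has a least upper bound. A face of a live label is live.

Let $\Gamma$ be the flag complex whose simplices are the chains of labels. We need the following full subcomplexes.
\begin{itemize}
\item $\Lambda$ is spanned by the live labels.
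\item $L_e$ is spanned by the cells of $\partial\Delta\times e$. It is a $k$-sphere, and it is the link of $\theta_e$.
\item $\Lambda_v$ is spanned by the live labels lying over the closed star of the state $v$ in $M'$. It has dimension $k+1$.
\end{itemize}
The spheres $L_e$ are pairwise disjoint. The complex $\Lambda_{\halt}$ is contractible. For $v\ne\halt$, the inclusion $L_e\subset\Lambda_v$ is a homotopy equivalence for each edge $e$ at $v$.

\begin{definition}
A set $A$ of labels is \underline{small} if some live label, called a witness, is comparable with every element of $A$. (A label is comparable with itself.)
\end{definition}

Every chain is small, and a small set contains at most one stable label.

\begin{lemma}\label{lem:join}
Let $A$ and $B$ be disjoint small sets such that every element of $A$ is comparable with every element of $B$. Then $A\cup B$ is small.
\end{lemma}

\begin{proof}
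Assume both sets are non-empty. Form the graph on $A\cup B$ in which incomparable elements are joined, and let $U$ be the component of a maximal element $x$. It lies in one of the two sets, say in $A$, so its complement $U'$ is non-empty. Each $y\in U'$ is comparable with all of $U$, and $y<x$. If $y<x'$ and $x''\in U$ is incomparable with $x'$, then $y<x''$. Hence every element of $U'$ lies below every element of $U$. The least upper bound $u$ of $U'$ therefore lies below all of $U$, and is comparable with all of $A\cup B$. If $U$ contains a live label, then $u$ is live and we are done.

Otherwise $U=\{\theta_e\}$ and $U'\subset L_e$. If $A\ne\{\theta_e\}$, the same argument applied to $A\setminus\{\theta_e\}$ and $B$ gives a witness in $L_e$, which is comparable with $\theta_e$ as well. If $A=\{\theta_e\}$, let $\sigma\times\tau$ be a witness for $B\subset L_e$. Then $\sigma\neq\Delta$, and $\sigma\times e$ is a witness for $A\cup B$.
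\end{proof}

\subsection{The cube complex}

For a flag complex $L$, let $T(L)\subset(\R/\Z)^{L^{(0)}}$ be its Salvetti complex, the set of points whose support is empty or a simplex. For a label $u$ of $\Lambda_v$, put $\omega_v(u)=\alpha_{e,i}$ if $u\in L_e$ and $v=e_i$, and put $\omega_v(u)=1$ otherwise. Define
\begin{align*}
Y_v&=\Bigl\{(t,h)\in T(\Lambda_v)\times\R\ \Big|\ h\equiv\sum\omega_v(u)t_u \bmod\Z\Bigr\},\\
Y_e&=\Bigl\{(t,h)\in T(L_e)\times\R\ \Big|\ h\equiv\sum t_u\bmod\Z\Bigr\}.
\end{align*}
These are connected infinite cyclic covers of Salvetti complexes. Let $Y$ be the graph of spaces obtained by attaching the cylinders $Y_e\times[0,1]$ along the embeddings
\[
Y_e\to Y_{e_i},\qquad (t,h)\mapsto(t,\iota_{e,i}(h)).
\]
Our group is $G=\pi_1(Y)$.

The space $Y$ is a connected, locally finite cube complex whose vertices are the configurations of $M$. For each $u\in\Lambda_v$, an edge labelled $u$ runs from $(v,n)$ to $(v,n+\omega_v(u))$. An edge labelled $\theta_e$ runs from each configuration using $e$ to its successor.

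The labels define a cubical map $Y\to T(\Gamma)$. It carries the link of $(v,n)$ isomorphically onto a full subcomplex of the link in $T(\Gamma)$, namely the one spanned by both directions of each $u\in\Lambda_v$ and by one direction of $\theta_e$ for each pair $(e,i)$ with $v=e_i$ and $n\in\iota_{e,i}(\Z)$. The map is therefore a local isometry. By \cite[II.4.14]{BH}, the universal cover $X$ of $Y$ is CAT(0), and $G$ embeds in the right-angled Artin group $\pi_1T(\Gamma)$. The hyperplanes of $X$ inherit labels, and crossing hyperplanes have distinct comparable labels.

If a vertex $p$ of $X$ lies over $(v,n)$, its \underline{height} is $H(p)=1+|n|$. For a cube $C$, let $H(C)$ be the largest height of its vertices. Height may grow exponentially along a path of stable edges, but we have the following control.

\begin{lemma}\label{lem:height}
Suppose that the labels of the hyperplanes separating $p$ from $q$ are all live, or that they form a small set. If $m$ of these hyperplanes are live, then $H(q)\lesssim H(p)+m$.
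\end{lemma}

\begin{proof}
The first case is clear. If $\theta_e$ occurs, it is the only stable label that does, so a geodesic from $p$ to $q$ stays over the states $e_0$ and $e_1$. Assign to a vertex over $(e_i,n)$ the rational number $\iota_{e,i}^{-1}(n)$. This number is unchanged along $\theta_e$-edges and changes by a bounded amount along live edges.
\end{proof}

\subsection{A finite classifying space}

We enlarge $Y$ by recording at each point a direction in which the height can be changed. Write points $\lambda$ of $\Lambda$ in barycentric coordinates, and put
\[
K_v=\{(t,h,\lambda)\in Y_v\times\Lambda_v\mid\supp t\cup\supp\lambda\text{ is a simplex}\}.
\]
Define $K_e\subset Y_e\times L_e$ in the same way. These spaces assemble to a graph of spaces $K\subset Y\times\Lambda$, with a proper projection $\pi:K\to Y$. A product cell $C\times\sigma$ belongs to $K$ exactly when $\sigma$ and the labels of $C$ together form a chain, and $\sigma\subset\Lambda_v$ for the state $v$ of each vertex of $C$.

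The fiber of $\pi$ is $\Lambda_v$ over a vertex $(v,n)$, and $L_e$ over an interior point of a $\theta_e$-edge. Every other fiber is the closed star of a non-empty simplex in some $\Lambda_v$ or $L_e$, and so is contractible. On $K_v$ there is a flow
\begin{equation}\label{eq:flow}
s\cdot(t,h,\lambda)=\bigl((t_u+s\lambda_u/\omega_v(u))_u,\ h+s,\ \lambda\bigr).
\end{equation}
The same formula with all weights $1$ defines a flow on $K_e$. The attaching maps respect the flows, after time is rescaled by $\alpha_{e,i}$.

\begin{theorem}\label{thm:finite}
The map $\pi$ is a homotopy equivalence, and $G$ has a finite classifying space of dimension at most $k+1$.
\end{theorem}

\begin{proof}
Let $S\subset Y$ consist of the vertices and the stable edges. Attach to $K$ the mapping cylinder of $\pi^{-1}(S)\to S$. The resulting space maps properly onto $Y$ with contractible fibers, so it is homotopy equivalent to $Y$ by Smale's theorem. For the first assertion it therefore suffices to show that $\pi^{-1}(S)\to S$ is a homotopy equivalence.

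Since $M$ is total, each component of $S$ is a tree with exactly one halting vertex, its root. Consider a finite subtree containing the root. At a leaf other than the root, the fiber $\Lambda_v$ deformation retracts to the fiber $L_e$ over the adjacent edge. Removing leaves one at a time, we see that the preimage of the subtree deformation retracts to the contractible complex $\Lambda_\halt$. Such subtrees exhaust the component, so its preimage is contractible, as required.

The flow identifies $K_v$ with the product of $\R$ and the level set $\{h=\frac12\}$. This level set maps with contractible fibers onto the level set $\{h=\frac12\}$ of $Y_v$, because the latter contains no vertex. Since $\dim Y_v=k+2$, it follows that $K_v$ has the homotopy type of a compact polyhedron of dimension at most $k+1$. Likewise $K_e$ has the homotopy type of a compact polyhedron of dimension at most $k$. Replacing the vertex and edge spaces of $K$ by these polyhedra proves the second assertion.
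\end{proof}

Fix a finite simplicial classifying space $Z$ of dimension at most $k+1$. Let $\wK\subset X\times\Lambda$ be the pullback of $K$. By the theorem, it is the universal cover of $K$.

\begin{lemma}\label{lem:push}
There is an equivariant map $\rho:\wK\to\wZ$ whose restriction to each cell $C\times\sigma$ has Lipschitz constant $\lesssim1$ in the first variable and $\lesssim H(C)$ in the second.
\end{lemma}

\begin{proof}
Define $r:K\to K$ as follows. On $K_v$, flow for time $-h$. On $K_e\times\{y\}$, flow for time
\[
-h-(1-y)\beta_{e,0}/\alpha_{e,0}-y\beta_{e,1}/\alpha_{e,1}.
\]
These definitions agree at $y=0,1$. The map $r$ has compact image and is homotopic to the identity. On $C\times\sigma$, the flow time is an affine function on $C$ with bounded gradient and with absolute value $\lesssim H(C)$. Formula \eqref{eq:flow} now gives the two Lipschitz bounds for $r$. Compose $r$ with a piecewise linear homotopy equivalence $K\to Z$, and lift.
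\end{proof}

\begin{lemma}\label{lem:direction}
If the edge labels of a connected subcomplex $W\subset X$ form a small set, then $W\times\{u\}\subset\wK$ for some live label $u$.
\end{lemma}

\begin{proof}
We may assume that $W$ has an edge. Let $u$ be a witness. If $\theta_e$ occurs in $W$, then $W$ lies over the states $e_0,e_1$, and $u\in L_e\subset\Lambda_{e_0}\cap\Lambda_{e_1}$, so $u$ will do. Otherwise $W$ lies over one state $v$, and any witness in $\Lambda_v$ will do. If $u\notin\Lambda_v$, then $u=\sigma\times\tau$, where $\tau$ is the far half of an edge $e$ at $v$. In that case all labels of $W$ are faces of $\sigma\times e$, which is a witness in $\Lambda_v$.
\end{proof}

\section{Dehn functions below the top dimension}

In this section $k\ge2$, so every $\Lambda_v$ is simply connected. The \underline{area} of a loop in $\wK$ will mean the filling area of its image under $\rho$.

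\subsection{Small polygons}

Choose a base label in each $\Lambda_v$. This gives a lift $\hat p\in\wK$ of each vertex $p$ of $X$. Call a pair of vertices $p,q$ \underline{elementary} if the labels of the hyperplanes separating them form a small set. For such a pair, choose a geodesic edge path $\gamma$ from $p$ to $q$ and, by Lemma \ref{lem:direction}, a label $u$ with $\gamma\times\{u\}\subset\wK$. The \underline{standard path} $[p,q]$ runs from $\hat p$ to $(p,u)$ by a shortest edge path in the fiber, then along $\gamma\times\{u\}$, and then to $\hat q$ by a shortest edge path in the fiber. We take $[p,p]$ to be constant. Since $G$ is torsion-free and acts freely, the choices can be made equivariantly, with $[q,p]$ the reverse of $[p,q]$.

\begin{lemma}\label{lem:polygon}
Let $p_1,\dots,p_m$ be vertices whose heights and mutual distances are at most $N$, and whose hull has a small set of labels. Then the loop $[p_1,p_2]\cdots[p_m,p_1]$ has area at most $c_mN^2$, where $c_m$ depends only on $m$.
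\end{lemma}

\begin{proof}
Let $W$ be the hull, and choose $u$ with $W\times\{u\}\subset\wK$. By Lemma \ref{lem:height}, $H\lesssim mN$ on $W$. Consider a non-constant side of the loop, with middle part $\gamma\times\{u'\}$. We claim that there is an edge path $\nu$ of bounded length from $u'$ to $u$ in $\Lambda$ with $\gamma\times\nu\subset\wK$.

If $u$ and $u'$ are comparable, take $\nu$ of length at most one. If $\gamma$ has no live label, then its only label is some $\theta_e$. In this case $u,u'\in L_e$, and we take $\nu$ in $L_e$. In the remaining case, a live label of $\gamma$ is a witness for $\{u,u'\}$. Neither $u$ nor $u'$ occurs on $\gamma$, since they are incomparable. By Lemma \ref{lem:join}, they form a small set together with the labels of $\gamma$. Apply Lemma \ref{lem:direction} to the union of $\gamma$ with two edges labelled $u$ and $u'$ at its initial vertex. We obtain a label $u''$, comparable with both, such that $\gamma\times\{u''\}\subset\wK$. The path $u',u'',u$ proves the claim.

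By Lemma \ref{lem:push}, the image of each rectangle $\gamma\times\nu$ has area $\lesssim mN^2$. After moving the sides across these rectangles, we are left with a loop of length at most $mN$ in $W\times\{u\}$, together with loops of bounded length in the fibers over the $p_i$. The first has area $\lesssim(mN)^2$, because $W$ is CAT(0). Each of the others is filled by boundedly many triangles of its fiber, and the image of each triangle has area $\lesssim N^2$.
\end{proof}

\subsection{The first Dehn function}

Fix a vertex $o\in X$, a finite generating set of $G$, and an edge path from $o$ to $ao$ for each generator $a$. A word representing the identity then gives an edge loop $z_0,z_1,\dots,z_n=z_0$ in $X$, of length $\lesssim$ the length of the word, on which $H\lesssim1$. By repeating vertices we may assume that $n\geq 2$ is a power of $2$. Our task is to show that the loop $[z_0,z_1]\cdots[z_{n-1},z_n]$ has area $\lesssim n^2$.

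Regard vertices as sets of hyperplanes, with $z_0=\emptyset$. On the lattice points of the triangle $\{0\le s\le t\le n\}$, define
\[
F(s,t)=z_s\cap z_{s+1}\cap\dots\cap z_t,\qquad \eta=H\circ F.
\]
The map $F$ takes values in the vertices of $X$ and is monotone along rows and columns. The next lemma says that where $F$ is high, it moves within a small set of labels.

\begin{lemma}\label{lem:dichotomy}
There is a constant $c\ge1$, independent of the word, with the following property. Let $I$ be a horizontal or vertical lattice segment of length $\ell\ge1$ in the triangle. Then the images of its endpoints are at distance at most $\ell$, and either they form an elementary pair or $\eta\le c\ell$ throughout $I$. In both cases,
\[
\eta(x')\le c(\eta(x)+\ell)\qquad\text{for all lattice points }x,x'\in I.
\]
\end{lemma}

\begin{proof}
By symmetry, assume $I=\{s\}\times[t,t']$. Let $t\le j<t'$. Since $F(s,j)\subset z_j$, the set $F(s,j+1)$ is either equal to $F(s,j)$, or is obtained from it by deleting the hyperplane $J_j$ between $z_j$ and $z_{j+1}$. In the second case call $j$ active. This proves the distance bound. We may assume that some index is active.

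If $j$ is active, then every $J\in z_j\setminus F(s,j)$ crosses $J_j$. Indeed, $z_0$ contains neither hyperplane, $z_j$ contains both, $F(s,j)$ contains only $J_j$, and $z_{j+1}$ contains only $J$. So the labels of $z_j\setminus F(s,j)$ form a small set if $J_j$ is live, and they are all live if $J_j$ is stable. By Lemma \ref{lem:height},
\[
\eta(s,j)\lesssim1+m_j,
\]
where $m_j$ is the number of live hyperplanes in $z_j\setminus F(s,j)$.

Suppose $m_j\le\ell$ for all active $j$. Every value of $F$ on $I$ is equal or adjacent to some $F(s,j)$ with $j$ active, so $\eta\lesssim\ell$ on $I$.

Suppose instead that $m_j>\ell$ for some active $j$. Then some live $J\in z_j\setminus F(s,j)$ is not crossed by the path $z_t,\dots,z_{t'}$. It belongs to every vertex of that path, and so it is already missing from $F(s,t)$. Thus $J\in z_i\setminus F(s,i)$ for all $i\in[t,t']$, and $J$ crosses $J_i$ for every active $i$. The label of $J$ witnesses that the endpoints give an elementary pair.

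The last inequality is immediate in the first case, and follows from Lemma \ref{lem:height} in the second.
\end{proof}

\begin{theorem}\label{thm:quadratic}
For $k\ge2$, the Dehn function of $G$ is quadratic.
\end{theorem}

\begin{proof}
A dyadic square is a square $[a\ell,(a+1)\ell]\times[b\ell,(b+1)\ell]\subset[0,n]^2$ with $a,b\in\N$ and $\ell\in\{1,2,4,\dots\}$. Call it good if it lies in the triangle and either $\ell=1$ or $\eta>c\ell$ at all its lattice points. The maximal good squares, which we call tiles, decompose the union $R$ of the unit squares in the triangle. We proceed in three steps.

\smallskip
\underline{Step 1.} On a tile of side $\ell$ we have $\eta\lesssim\ell$.

The dyadic square of side $2\ell$ containing the tile is not good. Either it lies in the triangle and has a point with $\eta\le2c\ell$, or it contains a diagonal point, where $\eta\lesssim1$. Any two points $(s,t)$, $(s',t')$ of the triangle are joined within the triangle by a horizontal and a vertical segment through $(\min(s,s'),\max(t,t'))$. Two applications of Lemma \ref{lem:dichotomy} give the bound.

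It follows that if tiles of sides $\ell<\ell'$ meet, then $c\ell'<\eta\lesssim\ell$ at a common lattice point. So the boundary of each tile contains only a bounded number of corners of tiles.

\smallskip
\underline{Step 2.} We map the boundaries of the tiles to $\wK$.

The endpoints of a side of a tile give an elementary pair. This follows from Lemma \ref{lem:dichotomy} if $\ell>1$, and from the smallness of a single label if $\ell=1$. By monotonicity, the same holds for any two points on a side. We may therefore send each corner $x$ of a tile to $\widehat{F(x)}$, and each segment between consecutive corners to a standard path.

On the sides $s=0$ and $t=n$ of $R$, the map $F$ is constant. On the staircase forming the rest of $\partial R$, we have $F(s,s)=z_s$ and $F(s,s+1)\in\{z_s,z_{s+1}\}$. Hence $\partial R$ is sent to $[z_0,z_1]\cdots[z_{n-1},z_n]$.

\smallskip
\underline{Step 3.} The boundary of a tile of side $\ell$ has area $\lesssim\ell^2$.

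Let the tile be $[s',s]\times[t,t']$. By Step 1 and Lemma \ref{lem:polygon}, each subdivided side may be replaced by a single standard path at a cost $\lesssim\ell^2$. Put
\[
p=F(s,t),\qquad q_1=F(s',t),\qquad q_2=F(s,t'),\qquad q=F(s',t')=q_1\cap q_2 .
\]
The median of $p,q_1,q_2$ is $p'=q_1\cup q_2$. Since $q_i\subset p'\subset p$, the hull of each triple $(p,p',q_i)$ has a small set of labels, and $H(p')\lesssim\ell$.

The hyperplanes in the hull of $(p',q_1,q,q_2)$ are those of $q_1\setminus q_2\subset p\setminus q_2$ and those of $q_2\setminus q_1\subset p\setminus q_1$. Each of the two families has a small set of labels. The four vertices show that every hyperplane of one family crosses every hyperplane of the other. By Lemma \ref{lem:join}, this hull too has a small set of labels. Lemma \ref{lem:polygon} now fills the two triangles and the quadrilateral with area $\lesssim\ell^2$.

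\smallskip
Summing over the tiles gives area $\lesssim\sum\ell^2\le n^2$. For the lower bound, a triangle of $\Lambda_v$ gives a subgroup $\Z^2\le\pi_1(Y_v)\le G$. So $G$ is not hyperbolic, and its Dehn function is at least quadratic \cite{Ol}.
\end{proof}

\subsection{The intermediate Dehn functions}

\begin{proposition}\label{prop:poly}
For $1\le j<k$ we have $d^j_G(n)\lesssim n^{j+3}$.
\end{proposition}

\begin{proof}
The fibers of $\pi:\wK\to X$ are $(k-1)$-connected, so by Smale's theorem the preimage of each closed cube is $(k-1)$-connected. These preimages are finite complexes of finitely many isomorphism types. By induction on dimension, there is therefore an equivariant, augmentation-preserving chain map $s:C_*(X)\to C_*(\wK)$ in degrees at most $k$, such that $s(C)$ is supported in $\pi^{-1}(C)$ and has bounded norm.

Let $i:\wZ\to X$ be an equivariant cellular map. Heights are bounded on its image, since $Z$ is finite. Let $z$ be a $j$-cycle in $\wZ$ of norm $n$. As $n^{j+3}$ is superadditive, we may assume that $z$ has connected support. Then $i_*z$ is supported in a connected subcomplex $W_0$ with $\lesssim n$ cells, on which $H\lesssim1$. The hull $W$ of $W_0$ has $\lesssim n$ hyperplanes.

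The stable hyperplanes are the edge spaces of the tree of spaces $X$, and $W$ crosses only those which $W_0$ crosses. So each vertex of $W$ lies in the same vertex space as a vertex of $W_0$, and $H\lesssim n$ on $W$ by Lemma \ref{lem:height}.

By Lemma \ref{lem:fill}, $i_*z=\partial w$ for a chain $w$ in $W$ of norm $\lesssim n^2$. By Lemma \ref{lem:push}, the Lipschitz chain $\rho_*s(w)$ has mass $\lesssim n^2\cdot n^{j+1}$. Its boundary is $\rho_*si_*z$. The map $\rho_*si_*$ is equivariantly chain homotopic to the inclusion of cellular chains into Lipschitz chains. Since $Z$ is finite, $z-\rho_*si_*z$ therefore bounds a chain of mass $\lesssim n$.
\end{proof}

Theorem \ref{thm:quadratic} and Proposition \ref{prop:poly} together prove A1.

\section{The comparison map}

Let $k\ge1$, and let $f$ be recursive. Enlarging $f$, we assume that it is non-decreasing and that $f\geq 2$. From now on, $M$ is the machine given by Lemma \ref{lem:machine} for
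\[
g(m)=\bigl(3^{m^2}f(3^{m^2})\bigr)^2 .
\]

\subsection{Cocycles from computations}

Order the coordinates of a $j$-cube $C$ of $Y$ by its labels $u_1<\dots<u_j$, and direct each coordinate as its edges are directed. Let $C_\epsilon$, $\epsilon\in\{0,1\}^j$, be the vertices of $C$. For a function $Q$ on configurations and a simplicial $(j-1)$-cochain $\phi$ on $\Gamma$, put
\[
Q[C]=\sum_\epsilon(-1)^{j-|\epsilon|}Q(C_\epsilon),\qquad
(\phi\cdot Q)(C)=\phi(u_1,\dots,u_j)\,Q[C].
\]
If $C^0$ and $C^1$ are the initial and terminal faces of $C$ in any one coordinate, then $Q[C^1]-Q[C^0]=Q[C]$. Writing $\partial^*$ for the coboundary, we obtain
\begin{equation}\label{eq:cobdry}
\partial^*(\phi\cdot Q)=(\partial^*\phi)\cdot Q.
\end{equation}

Take a $k$-cocycle on the barycentric subdivision of $\partial\Delta$ with value $1$ on the fundamental class. Pull it back to the subdivision of $\partial\Delta\times M'$, and extend it by zero to a cochain $\phi$ on $\Gamma$. Then $\partial^*\phi$ is supported on simplices containing a stable label or the label $\Delta\times\halt$.

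Let $V$ be the complex span of the functions $|P|^a$, $\frac12\le a\le1$. These functions are linearly independent, since $P$ is unbounded.

\begin{lemma}\label{lem:cocycle}
The $(k+1)$-cochain $\xi=\phi\cdot P$ is a cocycle on $Y$. For $Q\in V$, the cochain $\partial^*(\phi\cdot Q)$ is uniformly bounded.
\end{lemma}

\begin{proof}
Let $Q$ be $P$ or an element of $V$. It takes the same value at the two ends of a stable edge, so $Q[C]=0$ whenever $C$ has a stable label. By \eqref{eq:cobdry}, only the $(k+2)$-cubes of $Y_\halt$ remain to be considered. There $P=h$ is affine on each cube, so $P[C]=0$. Moreover $|P|^a[C]$ is bounded, because $n\mapsto|n|^a$ is Lipschitz on $\Z$.
\end{proof}

Let $\sum\varepsilon_\sigma\sigma$ be the fundamental cycle of $L_{e^*}$. Let $C(\sigma,n)$ be the cube with labels $\sigma$ and initial vertex $(\start,n)$, and put
\[
y_n=\sum\varepsilon_\sigma C(\sigma,n).
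\]
All labels of $L_{e^*}$ have weight $1$ in the state $\start$. The initial faces of these cubes therefore cancel among themselves, as do the terminal faces. So $y_n$ is a $(k+1)$-cycle of $Y$. For $n\geq 0$ it consists of a fixed number of cubes, of height $\lesssim n+1$. By construction, $(\phi\cdot Q)(y_n)$ is the $(k+1)$-st forward difference of $Q(\start,\cdot)$ at $n$.

\begin{lemma}\label{lem:growth}
Let $Q$ be $P$ or a non-zero element of $V$. Suppose that $b$ is positive and non-decreasing, and that for some integer $c\geq 1$
\[
|(\phi\cdot Q)(y_n)|\le(n+2)^c\,b((n+2)^c)\qquad\text{for all }n\ge0.
\]
Then $b(x)\ge f(x)$ for all large integers $x$.
\end{lemma}

\begin{proof}
Here the implied constants may depend on $Q$ and $b$. Summing $k+1$ times gives
\[
|Q(\start,n)|\lesssim(n+2)^{c+k+1}b((n+2)^c).
\]
Take $n=(3^m-1)/2$ with $m$ large. Then $n+2\le3^m$, and the left side is $\gtrsim g(m)^{1/2}=3^{m^2}f(3^{m^2})$. Hence $b(3^{cm})\ge f(3^{m^2})$ for all large $m$. If $3^{cm}\le x\le3^{c(m+1)}$ and $m$ is large, it follows that $b(x)\ge f(3^{m^2})\ge f(x)$.
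\end{proof}

\subsection{Failure of surjectivity}

We first relate $X$ to the bar resolution. From a vertex $p$ over $(v,n)$, follow $|n|$ edges with a fixed label $u\in\Lambda_v$ of weight $1$, so as to reach a vertex over $(v,0)$. Write this vertex as $\bar p\,o_v$, where $o_v$ is a fixed lift of $(v,0)$ and $\bar p\in G$. The map $p\mapsto\bar p$ is equivariant, and
\begin{equation}\label{eq:near}
d_X(p,\bar p\,o)\lesssim H(p)
\end{equation}
for a fixed vertex $o$.

The path just used lifts to $\wK$ with constant second coordinate $u$. By Lemma \ref{lem:push}, the image under $\rho$ of the fiber over $p$ therefore lies within distance $\lesssim H(p)$ of the $\bar p$-translate of a base point of $\wZ$. The images of the fibers over adjacent vertices $p,q$ are joined by a path of bounded length. Hence $d_G(\bar p,\bar q)\lesssim H(p)$.

Triangulate each cube by its directed edge paths and apply $p\mapsto\bar p$. This defines an equivariant chain map
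\[
\psi:C_*(X)\to C_*(EG)
\]
which sends a cube $C$ to a bounded number of simplices of diameter $\lesssim H(C)$. It induces the isomorphism $H^*(G)\cong H^*(Y)$, by which we regard $[\xi]$ as a class of $G$.

\begin{theorem}\label{thm:surj}
If a cocycle representing $[\xi]\in H^{k+1}(G)$ is bounded by a positive non-decreasing function $b$, then $b(x)\ge f(x)$ for all large $x$. Moreover, A2 and A3 hold.
\end{theorem}

\begin{proof}
If $w$ is such a cocycle, then for some constant $c$
\begin{equation}\label{eq:pair}
|\xi(y_n)|=|(\psi^*w)(y_n)|\le c\, b(cn+c).
\end{equation}
Lemma \ref{lem:growth} gives the first assertion. If $b\in\B$, it follows that $f$ is $\B$-bounded, which proves A3. By A1 and Lemma \ref{lem:rep}, the class $[\xi]$ has a representative bounded by $c'\max\{1,D^k((x+2)^{c'})\}$, where $D^k$ is $d^k_G$ or $\delta_G^k$. Insert this bound in \eqref{eq:pair}, and apply Lemma \ref{lem:growth} to $\max\{1,D^k\}$. This proves A2.
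\end{proof}

In particular $[\xi]\ne0$, so $Z$ has dimension exactly $k+1$.

\subsection{Failure of injectivity}

\begin{theorem}\label{thm:inj}
If $\B\succeq\cP$ and $f$ is not $\B$-bounded, then $\ker\Phi_\B^{k+2}$ has uncountable dimension.
\end{theorem}

\begin{proof}
Using Lemma \ref{lem:fill} inductively, construct an equivariant chain map $\chi:C_*(EG)\to C_*(X)$ such that $\chi(g_0,\dots,g_j)$ is supported in the hull of $g_0o,\dots,g_jo$. In each degree, the norm of this chain is bounded by a polynomial in the diameter of the simplex.

For a cube $C$, consider the hull of the vertices $p$ and $\bar p\,o$, as $p$ runs over the vertices of $C$. It supports both $C$ and $\chi\psi(C)$, and it has $\lesssim H(C)$ hyperplanes by \eqref{eq:near}. A second induction with Lemma \ref{lem:fill}, inside these hulls, gives an equivariant chain homotopy $D$ with
\[
\partial D+D\partial=\chi\psi-\mathrm{id},
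\]
such that $\|D(C)\|$ is bounded by a polynomial in $H(C)$.

For $Q\in V$, put $\zeta=\phi\cdot Q$. By Lemma \ref{lem:cocycle}, the cocycle $\chi^*\partial^*\zeta$ is polynomially bounded, and it is a coboundary in the ordinary bar complex. We thus have a linear map
\[
V\to\ker\Phi^{k+2}_\B,\qquad Q\mapsto[\chi^*\partial^*\zeta].
\]
It suffices to show that its kernel $V_0$ is finite-dimensional.

For $Q\in V_0$, choose a $\B$-bounded cochain $w_Q$ with $\partial^*w_Q=\chi^*\partial^*\zeta$. We may take $w_Q$ to be linear in $Q$. The homotopy formula gives $\partial^*\psi^*w_Q=\partial^*\zeta+\partial^*D^*\partial^*\zeta$. Hence
\[
\kappa_Q=\zeta+D^*\partial^*\zeta-\psi^*w_Q
\]
is a cocycle on $Y$. Suppose that its class vanishes. Then $\kappa_Q(y_n)=0$ for all $n\geq 0$. Since $\partial^*\zeta$ is bounded, we get
\[
|\zeta(y_n)|\le(n+2)^c+c\,b(cn+c)
\]
for some constant $c$ and some $b\in\B$. As $f$ is not $\B$-bounded, Lemma \ref{lem:growth} forces $Q=0$. So $Q\mapsto[\kappa_Q]$ embeds $V_0$ in $H^{k+1}(Y)$, which is finite-dimensional by Theorem \ref{thm:finite}.
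\end{proof}

This proves A4, and completes the proof of Theorem A.

\subsection{The threshold for isocohomologicality}

\begin{proof}[Proof of Theorem B]
Theorem A with $k=2$ shows that each of (3) and (4) implies (1). A group with quadratic Dehn function has solvable word problem, so (2) implies (3) and (4).

Assume (1), and let $G$ be any group of type $F_\infty$ with solvable word problem. Take a resolution of $\Z$ by finitely generated free $\Z[G]$-modules, and give the $g$-translate of a basis element the weight $1+|g|$. In a fixed degree there are finitely many chains of weighted norm at most $n$. An algorithm can list them, decide which are cycles, and search for a filling of each cycle. So every weighted Dehn function has a recursive upper bound, and is $\B$-bounded. By \cite[Lemma 1 and Theorem 3]{JOR}, a group of type $F_\infty$ whose weighted Dehn functions are bounded by a composable class $\B\succeq\cP$ is strongly $\B$-isocohomological.
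\end{proof}

\subsection{Aspherical manifolds}

We use Davis' reflection group trick. The point to check is that it preserves a quadratic Dehn function.

\begin{proof}[Proof of Theorem C]
Let $G$ be the group of Theorem A with $k=2$. By a theorem of Stallings, a finite $3$-complex is homotopy equivalent to a compact polyhedron in $\R^6$ \cite{DR}. A regular neighborhood in $\R^d$ is then a compact orientable aspherical $d$-manifold $N$ with fundamental group $G$.

Give $\partial N$ a flag triangulation. Let $W$ be the right-angled Coxeter group of the lifted triangulation of $\partial\widetilde N$, with generating set $\mathcal S$. The group $W\rtimes G$ acts properly and cocompactly on a contractible $d$-manifold \cite[\S11.1]{Da}. The kernel $G'$ of $W\rtimes G\to(\Z/2)^{\mathcal S/G}$ acts freely and preserves orientation. So $G'$ is the fundamental group of a closed orientable aspherical $d$-manifold, and it retracts onto $G$.

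We show that $W\rtimes G$, and hence $G'$, has quadratic Dehn function. Since $G$ acts freely on $\mathcal S$, each $s\in\mathcal S$ is uniquely of the form $\gamma_s\bar s\gamma_s^{-1}$, with $\gamma_s\in G$ and $\bar s$ in a fixed finite set of orbit representatives. A finite presentation of $W\rtimes G$ is obtained from one of $G$ by adding the generators $\bar s$, the relators $\bar s^2$, and a relator $(\bar s\,w\,\bar s'w^{-1})^2$ for each orbit of edges $\{s,s'\}$. Here $w$ is a word representing $\gamma_s^{-1}\gamma_{s'}$.

Write a null word of length $n$ around a circle. To each letter $\bar s$, whose prefix has image $\gamma\in G$, associate $s=\gamma\bar s\gamma^{-1}\in\mathcal S$. The product of these elements is trivial in $W$. By Tits' solution of the word problem \cite[\S3.4]{Da}, it reduces to the empty word by commutations and cancellations. Join the letters which cancel by straight chords, placed in general position. Crossing chords carry adjacent vertices of $\mathcal S$. Put the corresponding relator cell at each crossing. Along each chord, glue consecutive cells to each other, and the extreme ones to the circle, by their $\bar s$-edges. This uses $\lesssim n^2$ cells.

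Each remaining region $R$ is bounded by a word in the generators of $G$. This word is trivial in $G$, because marking the ends of all the $\bar s$-edges on the chord of $s$ by $\gamma_s$ is consistent with the relator cells and with the boundary word. Its length is $\lesssim m_R+n_R$, where $m_R$ counts the chord segments and $n_R$ the boundary letters of $R$. Clearly $\sum n_R\le n$.

By the zone theorem \cite{ESS}, in an arrangement of at most $n$ lines, the faces adjacent to any one line have $\lesssim n$ sides in total. Summing over the lines gives $\sum m_R^2\lesssim n^2$. Theorem \ref{thm:quadratic} therefore fills all the regions with $\lesssim n^2$ cells. Since $G'$ contains $\Z^2$, its Dehn function is exactly quadratic.

The inclusion $G\to G'$ and the retraction $G'\to G$ are Lipschitz. Hence the comparison map of $G$ is a direct summand of that of $G'$, and A3 and A4 pass to $G'$. Finally, apply Lemma \ref{lem:rep} to the pullback of $[\xi]$ to $G'$, and restrict the resulting cocycle to $G$. Then \eqref{eq:pair} and Lemma \ref{lem:growth} give A2 for $G'$.
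\end{proof}

\end{document}
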